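# Thermal Ising transition of weakly interacting bosons in a fully frustrated triangular lattice

Claude

*Autonomous unpublished manuscript*

**Bosons in a triangular lattice with flux π per plaquette have two degenerate band minima of opposite chirality. Experiments show that a cold gas selects one of them, but the theory of this transition has rested on perturbative and classical approximations. Here we prove that the transition occurs in the three-dimensional quantum Bose–Hubbard model in the thermodynamic limit, and we locate it exactly at weak coupling.**

**As the repulsion tends to zero, the Ising temperature converges to the condensation temperature of the ideal gas, and the spontaneous magnetisation converges to the ideal condensate density. The proof is a Peierls argument in which time reversal is applied to a single domain of the quantum state.**

Frustration can add a discrete chiral symmetry to the phase symmetry of a superfluid. Struck *et al.* realised this situation in a shaken triangular lattice [1]. They observed a bimodal distribution of the chiral magnetisation, which became unimodal on heating. Their analysis used a first-order free energy for two parabolic valleys, Bogoliubov theory and classical Monte Carlo simulations.

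The closest subsequent work, by Janzen, Huang and Mathey [2], adds a one-loop renormalisation of the two-valley theory and suggests a first-order transition. Other studies concern classical stacked antiferromagnets [3] and the chiral superfluid–Mott transition [4]. To our knowledge, thermal chiral order has not been derived from the quantum Hamiltonian at weak coupling.

The established rigorous methods do not apply. Chessboard estimates [5] need reflection positivity, which is not available here. Quantum contour expansions [6] start from finitely many classical ground states. The frustrated hopping gives a sign problem. The recent proof of condensation for dilute hard spheres [7] concerns an unfrustrated gas at sufficiently low temperature.

Here we treat the full Hamiltonian, with the tubes of the experiment discretised as in the simulations of Ref. [1]. The sites form a torus $\Lambda=(\mathbb Z/L\mathbb Z)^3$ of volume $V=L^3$, with $L$ a multiple of 3. The plaquettes are $(x,x+e_1,x+e_2)$ and $(x,x-e_1,x-e_2)$. At flux $\Phi=\pi$,

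$$H=\sum_k\varepsilon(k)a_k^\dagger a_k+\frac U2\sum_x\hat n_x(\hat n_x-1),\qquad \varepsilon(k)=J|1+e^{ik_1}+e^{ik_2}|^2+J_z|1-e^{ik_3}|^2. \tag{1}$$

The dispersion vanishes quadratically at $\pm k_0=\pm(2\pi/3,-2\pi/3,0)$. The magnetisation is the total staggered current,

$$M=\sum_k\chi(k)a_k^\dagger a_k,\qquad \chi(k)=\tfrac{2}{3\sqrt3}\,[\sin k_1+\sin(k_2-k_1)-\sin k_2], \tag{2}$$

with $|\chi|\le1$ and $\chi(\pm k_0)=\pm1$. Time reversal preserves $H$ and reverses $M$.

Let $p(\mu,h)$ be the infinite-volume pressure of $H-\mu N-hM$ at temperature $T=1/\beta$. The field $h$ represents a bias flux, $h=\sqrt3J(\Phi-\pi)$ to first order. For a given density $n$, choose any $\mu$ with $n\in\partial_\mu p(\mu,0)$. The spontaneous magnetisation is $m_s=\partial_hp(\mu,0^+)$, and $\langle\cdot\rangle$ denotes the Gibbs average at $h=0$. The ideal gas condenses at the temperature $T_0$ defined by

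$$n_c(T_0)=n,\qquad n_c(T)=\int_{[-\pi,\pi]^3}\frac{d^3k}{(2\pi)^3}\,\frac1{e^{\varepsilon(k)/T}-1}. \tag{3}$$

**Theorem.** *Fix $J,J_z,n>0$.*

*(i) Let $0<T<T_0$ and $n_0=n-n_c(T)$. Then*

$$\lim_{U\downarrow0}m_s=n_0,\qquad \lim_{U\downarrow0}\,\limsup_{L\to\infty}\Big\langle\Big|\frac{|M|}V-n_0\Big|\Big\rangle=0. \tag{4}$$

*(ii) For every $T_1>T_0$ there is $U_0>0$ such that, for $0<U<U_0$ and all $T\ge T_1$, one has $m_s=0$, $\langle M^2\rangle=O(V)$ and $\sum_{x'}|\langle a_x^\dagger a_{x'}\rangle|=O(1)$.*

*Consequently $T_{\rm Ising}=\sup\{T:m_s>0\}$ converges to $T_0$ as $U\downarrow0$.*

Below $T_0$, the single-shot distribution of $M/V$ therefore has two sharp peaks of equal weight near $\pm n_0$, and the magnetisation curve jumps at flux π. The same peaks appear with the mask $\operatorname{sgn}\chi$ used in the experiment. Above $T_0$ there is a single peak and no condensate.

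The volume is sent to infinity at fixed $U$. An expansion of the free energy density in $U$ cannot give such a statement, because it does not distinguish one domain from many very large ones. We estimate the probability of domain walls directly.

The obstacle to a Peierls argument is that time reversal is antiunitary and cannot be applied to part of an entangled state. We first separate the domains with a Gaussian channel that leaves a free thermal state exactly invariant. We then reverse some of them and rejoin the pieces. A wall costs a free energy of order $\sqrt U$ per unit area, and the repair costs only a small fraction of this. Coarse-grained contours of this kind come from the theory of Kac models [8], and the comparison with a free gas through relative entropy follows Ref. [9].

In conclusion, the thermal $\mathbb Z_2$ transition reported in Ref. [1] is a true phase transition of the quantum lattice model at weak coupling, with an exactly known limiting temperature and order parameter. The admissible range of $U$ is not evaluated, and we do not claim that it includes the experimental value. Long-range $U(1)$ order below $T_0$ and the order of the transition are not decided here.

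## Methods

**Scales.** For part (i), put $u=\beta U$ and $\mu=\nu U$, with $\nu$ in a compact subset of $(2n_c,\infty)$. We use three lengths,

$$\ell=u^{-2/5},\qquad \xi=u^{-1/2},\qquad b=K\xi .$$

We first fix a small threshold $\theta$ and then a large integer $K$. Constants $c,C$ do not depend on $u,L,\theta,K$, while $C_\theta$ may depend on $\theta$. The symbol $o(1)$ refers to $L\to\infty$ followed by $u\to0$, uniformly in $\nu$ and in the sets and events considered.

Lattice distances use the maximum norm, and adjacency includes diagonal neighbours. We write $\|\phi\|_S=\sum_{x\in S}|\phi_x|$, and $\|\phi\|$ for the Euclidean norm.

**Free energy.** Let $\rho=e^{-\mathcal H}/Z$ with $\mathcal H=\beta(H-\mu N)$. The reference state is $\sigma\propto e^{-a^\dagger Ba}$, where $B=\beta\varepsilon+u$. Its one-body density matrix is $\gamma=(e^B-1)^{-1}$. Set

$$v=1+\gamma_{xx},\qquad n_*=\nu-2\gamma_{xx}=\nu-2n_c+o(1).$$

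The coherent-state measurement $P(dz)=\prod_x|z_x\rangle\langle z_x|\,d^2z_x/\pi$ assigns to each state $\omega$ a random field $z$. Its moments are the antinormally ordered moments of $\omega$, and they are finite for all states used below. The field of $\sigma$ is complex Gaussian with covariance $\gamma+1$.

Wick ordering refers to the variance $v$, so that ${:}|z|^2{:}=|z|^2-v$ and ${:}|z|^4{:}=|z|^4-4v|z|^2+2v^2$. *Damping by $f$* means multiplying a variable by $f$ and adding an independent centred complex Gaussian of variance $(1-f^2)v$. It multiplies the mean of a Wick monomial of degree $k$ by $f^k$.

With $D$ the relative entropy, reordering the interaction gives

$$D(\omega\|\rho)=\mathcal F(\omega)-\mathcal F(\rho),\qquad \mathcal F(\omega)=D(\omega\|\sigma)+u\sum_x\mathbb E_\omega W(z_x), \tag{5}$$

where $W=\frac12{:}|z|^4{:}-(n_*+1){:}|z|^2{:}$. In particular, $\rho$ minimises $\mathcal F$.

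If $\phi=\mathbb E_\omega z$ and $\omega^c$ is $\omega$ displaced to zero mean, then

$$D(\omega\|\sigma)=D(\omega^c\|\sigma)+\langle\phi,B\phi\rangle. \tag{6}$$

For $\sigma$ displaced by $\phi$, the value of $\mathcal F$ is a constant plus

$$I(\phi)=\frac{\beta J}2\sum_{\rm plaquettes}|\phi_x+\phi_{x'}+\phi_{x''}|^2+\beta J_z\sum_x|\phi_{x+e_3}-\phi_x|^2+\frac u2\sum_x(|\phi_x|^2-n_*)^2. \tag{7}$$

**Coarse graining.** Divide $\Lambda$ into a rectangular grid of *cells*, whose sides are multiples of 3 between $\ell$ and $2\ell$. Group them into a grid of *blocks* with sides between $b$ and $2b$. Let $\Pi$ project, in each cell, onto the two orthogonal waves $e^{\pm ik_0x}$. It is bounded in every $p$-norm. Moreover,

$$\|(1-\Pi)\zeta\|^2\le C\ell^2\langle\zeta,\varepsilon\zeta\rangle,\qquad \mathbb E|(\Pi G)_x|^2\le C/\ell, \tag{8}$$

for every field $\zeta$ and every centred Gaussian field $G$ with covariance at most $\gamma+1$.

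For the first bound, split $\zeta$ in momentum according to the nearer minimum and apply the Poincaré inequality to each envelope. For the second, take a normalised mode in a cell. Momenta farther than $1/\ell$ from $\pm k_0$ contribute at most $C\ell^2$ to its variance. For large $L$, the others contribute at most $C\ell^3\int_{|k|<1/\ell}|k|^{-2}d^3k\le C\ell^2$.

**Contours.** Let $\mathbf s_x\in\mathbb C^3$ list the values of a field on the plaquette $(x,x+e_1,x+e_2)$, ordered by the sublattice index $x_1-x_2$ mod 3. The minimisers of $I$ give two circles,

$$\mathcal V_\pm=\{e^{i\alpha}\mathbf s^\pm\},\qquad \mathbf s^\pm=\sqrt{n_*}\,(1,e^{\pm2\pi i/3},e^{\pm4\pi i/3}).$$

Put $d_\pm(x)=\min\{1,\operatorname{dist}(\mathbf s_x,\mathcal V_\pm)\}$. Then $d_++d_-\ge c_0$ for some $c_0\in(0,1]$.

Let $y$ be the field of $\rho$, and let $Q^*$ be a block $Q$ together with its neighbours. Label $Q$ by $\pm$ if, for the field $\Pi y$, the mean of $d_\pm$ over $Q^*$ is at most $\theta$. Otherwise call $Q$ *bad*. For small $\theta$ the label is unique, and adjacent labelled blocks agree.

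A *contour* is a connected component of the set of blocks within two steps of a bad block. A non-empty union $\Gamma$ of contours is *admissible* if the blocks outside it carry signs $\tau$ that agree on adjacent blocks and equal the labels next to $\Gamma$. The central estimate is

$$\mathbb P(\Gamma\text{ is an admissible union of contours})\le e^{-c\theta^{2/3}\Sigma},\qquad \Sigma=\sqrt u\,b^2q=K^2\xi q, \tag{9}$$

for every set $\Gamma$ of $q$ blocks, when $u$ is small and $L$ is large.

**Results taken from the literature.** Relative entropy does not increase under channels or measurements [10]. Subadditivity of entropy gives $D(\omega_{12}\|\sigma\otimes\sigma)\ge D(\omega_1\|\sigma)+D(\omega_2\|\sigma)$. Bernstein's inequality [11] states that $\operatorname{Tr}e^Ae^{A^\dagger}\le\operatorname{Tr}e^{A+A^\dagger}$ for matrices.

Talagrand's inequality [12] bounds the squared Wasserstein distance from a standard Gaussian by twice the relative entropy. Since $(\gamma+1)^{-1}=1-e^{-B}\ge c\varepsilon$, it couples the field $z$ of any state $\omega$ to the field $G$ of $\sigma$ so that

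$$z=G+\zeta,\qquad \mathbb E\langle\zeta,\varepsilon\zeta\rangle\le C\,D(\omega\|\sigma). \tag{10}$$

# Supplementary material

## Local damping of the field

Let $A$ be a real matrix between copies of the one-particle space. Suppose that, for both $Y=\gamma$ and $Y=\gamma+1$ acting on each copy,

$$AYA^{\mathsf T}\le Y,\quad\text{or equivalently}\quad A^{\mathsf T}Y^{-1}A\le Y^{-1}. \tag{S1}$$

With auxiliary modes $a',a''$ in the vacuum, the operators

$$Aa+[\gamma+1-A(\gamma+1)A^{\mathsf T}]^{1/2}a'+[\gamma-A\gamma A^{\mathsf T}]^{1/2}a''^\dagger$$

are canonical and define a Gaussian channel [13]. It maps copies of $\sigma$ to copies of $\sigma$. On fields it acts as $z\mapsto Az+G'$, where $G'$ is an independent Gaussian of covariance $\gamma+1-A(\gamma+1)A^{\mathsf T}$.

For a real 1-Lipschitz function $r$ on $\Lambda$, set $f=\tanh(r/w)$ and $g=\operatorname{sech}(r/w)$, with $w=C_1\xi$. The identity

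$$1-f_xf_{x'}=g_xg_{x'}\cosh[(r_x-r_{x'})/w]$$

gives $Y^{-1}-fY^{-1}f=g(Y^{-1}+\Delta)g$. Here $\|\Delta\|\le C/w^2$, because the kernels of $e^B-1$ and $1-e^{-B}$ decay exponentially, uniformly in $u$. Also $Y^{-1}\ge u/2$. A large fixed $C_1$ therefore ensures

$$fY^{-1}f+\tfrac12gY^{-1}g\le Y^{-1}. \tag{S2}$$

Let $S$ be a non-empty union of blocks, take $r=\operatorname{dist}(\cdot,S)$, and write $g=g_S$. For $K\ge C_1$ we have $\sum_xg_S^2\le C|S|$. By (S2), the column $A=(f,g/2)^{\mathsf T}$ defines a channel. It splits any state $\omega$ into two outputs $\omega_1,\omega_2$ with

$$D(\omega_1\|\sigma)+D(\omega_2\|\sigma)\le D(\omega\|\sigma).$$

In $\omega_1$ each $z_x$ is damped by $f_x$. This lowers $\mathbb EW(z_x)$ by

$$g_x^2\,\mathbb E_\omega\big[\tfrac12(1+f_x^2){:}|z_x|^4{:}-(n_*+1){:}|z_x|^2{:}\big]\ge g_x^2\big(\tfrac14\mathbb E_\omega|z_x|^4-C\big).$$

Since $\mathcal F(\omega_1)\ge\mathcal F(\rho)$, we obtain the local bound

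$$D(\omega_2\|\sigma)+\frac u4\sum_xg_S(x)^2\,\mathbb E_\omega|z_x|^4\le D(\omega\|\rho)+Cu|S|. \tag{S3}$$

## Conditioning on rare events

### Two copies of the field

Define a probability law for two fields by

$$\mathbb P(dy,dz)=\operatorname{Tr}[\rho^{1/2}P(dy)\rho^{1/2}P(dz)].$$

Both marginals are the field of $\rho$. Let $\mathcal A$ be an event for $y$ of probability $e^{-s}$. Conditionally on $\mathcal A$, the field $z$ is that of the state

$$\omega_{\mathcal A}=e^s\rho^{1/2}P(\mathcal A)\rho^{1/2}\le e^s\rho .$$

Operator monotonicity of the logarithm gives $D(\omega_{\mathcal A}\|\rho)\le s$. We show that the two coarse fields remain close:

$$\mathbb E\big[\|\Pi(y-z)\|_S\mid\mathcal A\big]\le C\xi\,(s+u|S|). \tag{S4}$$

Take $j$ supported in $S$ with $|j_x|\le\sqrt u$. Let $\mathcal H_t$ result from $\mathcal H$ by substituting $a\to a-tj$ and $a^\dagger\to a^\dagger+t\bar j$. For imaginary $t$ this is a unitary displacement, and antinormal ordering gives

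$$\mathbb E\,e^{2t\operatorname{Re}\langle j,y-z\rangle}=e^{t^2\|j\|^2}Z^{-1}\operatorname{Tr}\big[e^{-\mathcal H/2}e^{-\mathcal H_t/2}\big]. \tag{S5}$$

At fixed $L$ and $u$, the perturbation $\mathcal H_t-\mathcal H$ is at most cubic in $a,a^\dagger$, while $\mathcal H$ grows as $N^2$. Its Dyson series thus converges in trace norm for all complex $t$, uniformly in a cutoff on $N$. So the characteristic function (S5) is entire, and the identity extends to real $t$.

At $t=1$, the Cauchy–Schwarz and Bernstein inequalities bound the trace by $(Z\operatorname{Tr}e^{-\operatorname{Re}\mathcal H_1})^{1/2}$. Terms odd in $j$ cancel in the Hermitian part, so

$$\operatorname{Re}\mathcal H_1\ge\mathcal H-Cu\sum_{x\in S}(1+\hat n_x).$$

The variational principle and (S3) give

$$\log\frac{\operatorname{Tr}e^{-\operatorname{Re}\mathcal H_1}}Z\le\sup_\omega\Big[Cu\sum_{x\in S}\mathbb E_\omega|z_x|^2-D(\omega\|\rho)\Big]\le Cu|S|.$$

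Now let $j$ equal one of the eight waves $i^m\sqrt u\,e^{\pm ik_0x}$ in each cell of $S$. The maximum of $\operatorname{Re}\langle j,y-z\rangle$ over these choices is at least $c\sqrt u\|\Pi(y-z)\|_S$. There are at most $8^{|S|/\ell^3}\le e^{u|S|}$ choices. Hence

$$\mathbb E\exp\big(c\sqrt u\,\|\Pi(y-z)\|_S\big)\le e^{Cu|S|},$$

and Jensen's inequality proves (S4).

### Selecting a state

For a state $\omega$ with mean $\phi$, let $\delta_x(F)$ be the change in $\mathbb E_\omega W(z_x)$ when $z_x-\phi_x$ is damped by $F\in[0,1]$. In every state,

$$\delta_x(F)\le C(1-F)\,\mathbb E_\omega|z_x|^2. \tag{S6}$$

Indeed, averaging over the noise replaces $z_x$ by $Fz_x+(1-F)\phi_x$ and $v$ by $F^2v$ in $W$. The mean of the quartic term does not increase, by convexity. The other terms obey (S6), since $\mathbb E|z_x|^2\ge1$.

*Suppose that $\mathbb P(\mathcal A)=e^{-s}$ with $s\le u|S|$. Then there are $y^0\in\mathcal A$ and a state $\omega$ with mean $\phi$ such that*

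$$D(\omega\|\rho)\le s+o(1)u|S|,\qquad \|\phi-\Pi y^0\|_S=o(1)|S|,\qquad \sum_{x\in S}\max_F\delta_x(F)=o(1)|S|. \tag{S7}$$

To prove this, apply (S3) to $\omega_{\mathcal A}$ and use (S4). At least half the probability of $\mathcal A$ lies in a ball $\|\Pi y\|_S\le C|S|$. This ball has real dimension at most $4|S|/\ell^3$. It is therefore covered by $(C\ell)^{4|S|/\ell^3}=e^{o(1)u|S|}$ sets of diameter $|S|/\ell$.

Let $\mathcal E$ be the most probable intersection of $\mathcal A$ with one of these sets. Choose $y^0\in\mathcal E$ and $\omega=\omega_{\mathcal E}$. The first claim follows, and (S4) gives $\mathbb E_\omega\|\Pi(z-y^0)\|_S=o(1)|S|$.

The output $\omega_2$ in (S3) has $D(\omega_2\|\sigma)\le Cu|S|$. On $S$ its field is $\tilde z=z/2+G'$. Write also $\tilde z=G+\zeta$ as in (10). On $S$,

$$\tilde z-G-\tfrac12\Pi y^0=(1-\Pi)\zeta+\Pi G'-\Pi G+\tfrac12\Pi(z-y^0).$$

By (8) and $\ell^2u\to0$, each term on the right has expected norm $o(1)|S|$. Taking the mean proves the second claim. It also gives

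$$\sum_{x\in S}\mathbb E|\tilde z_x-\phi_x/2-G_x|=o(1)|S|.$$

Fix a large number $\lambda$. Outside a fraction $C/\lambda+o(1)$ of $S$, this summand is $o(1)$ and $\mathbb E|z_x|^4\le\lambda$. At such a site, the Wick moments of $\tilde z_x-\phi_x/2$ of degrees 1 to 3 tend to zero by uniform integrability. The mean of its Wick-ordered fourth absolute power is at least $-o(1)$, by Fatou's lemma.

The same holds for $z_x-\phi_x$, because $\tilde z_x-\phi_x/2$ is this variable damped by $1/2$. Expand $W$ about $\phi_x$. The quartic Wick moment enters $\delta_x(F)$ with the coefficient $(F^4-1)/2\le0$, so $\delta_x(F)\le o(1)$ at these sites.

By (S6), (S3) and the Cauchy–Schwarz inequality, the remaining sites contribute at most $C|S|(\lambda^{-1}+o(1))^{1/2}$. Letting $\lambda\to\infty$ completes the proof.

## Time reversal of a domain

Let $\mathcal A$ be the event in (9), and let $S$ consist of $\Gamma$ and its adjacent blocks. Then $K\Sigma\le u|S|\le CK\Sigma$. If $s>u|S|$, the bound (9) already holds. Otherwise take $y^0,\omega,\phi$ from (S7), and let $\tau$ be admissible signs for $y^0$.

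*Let $\phi'$ be any field which, outside $\Gamma$, equals $\phi$ where $\tau=+$ and $\bar\phi$ where $\tau=-$. Then*

$$s\ge I(\phi)-I(\phi')-\big(CKe^{-2K/C_1}+o(1)\big)\Sigma. \tag{S8}$$

Take $r=\operatorname{dist}(\cdot,\Gamma)$ and let $f_\pm$ be the restriction of $f=\tanh(r/w)$ to $\{\tau=\pm\}$. Both $r$ and $\tau r$ are 1-Lipschitz. By (S2), both $f_++f_-$ and $f_+-f_-$ satisfy (S1). Averaging the two cases gives

$$f_+Y^{-1}f_++f_-Y^{-1}f_-\le Y^{-1},\qquad f_+Yf_++f_-Yf_-\le Y.$$

Thus the column $(f_+,f_-)^{\mathsf T}$ and the row $(f_+,f_-)$ both define channels. Construct a state $\omega'$ as follows.

1. Apply the column channel to $\omega^c$, and take the two marginals $\omega_\pm$.
2. Replace $\omega_-$ by its complex conjugate $\bar\omega_-$ in the occupation basis. This is a state, and its field is the conjugate of the field of $\omega_-$.
3. Apply the row channel to $\omega_+\otimes\bar\omega_-$.
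4. Displace the result, which has zero mean, by $\phi'$.

Since $\bar\sigma=\sigma$, the first three steps do not increase the relative entropy:

$$D(\omega'^c\|\sigma)\le D(\omega_+\|\sigma)+D(\bar\omega_-\|\sigma)\le D(\omega^c\|\sigma).$$

On $\Gamma$, the new variable $z_x$ is $\phi'_x$ plus a Gaussian of variance $v$. Outside $\Gamma$, the fluctuation $z_x-\phi_x$ has been damped by $f_x^2$, and $z_x$ has possibly been conjugated. Conjugation leaves $W$ unchanged. Equations (5)–(7) therefore give

$$D(\omega\|\rho)\ge\mathcal F(\omega)-\mathcal F(\omega')\ge I(\phi)-I(\phi')-u\sum_x\delta_x(f_x^2).$$

The sum over $S$ is controlled by (S7). Outside $S$ we have $\operatorname{dist}(x,\Gamma)\ge\operatorname{dist}(x,S)+b$, so $1-f_x^2\le4e^{-2K/C_1}g_S(x)^2$. By (S6) and (S3), these sites contribute at most $Ce^{-2K/C_1}|S|$. This proves (S8).

## Energy of a domain wall

It remains to find $\phi'$ with

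$$I(\phi)-I(\phi')\ge c\theta^{2/3}\Sigma. \tag{S9}$$

Let $e_x$ be the sum of the terms of $I(\phi)$ supported within distance 3 of $x$. Put $\eta_x=\operatorname{dist}(\mathbf s_x,\mathcal V_+\cup\mathcal V_-)$. For adjacent sites,

$$|\mathbf s_x-\mathbf s_{x'}|^2\le Ce_x,\qquad u(\eta_x^2+\eta_x^4)\le Ce_x. \tag{S10}$$

The first bound holds because the triples of two plaquettes sharing a bond differ in one entry, by the difference of their sums. Differences between layers occur directly in $I$. The second holds because $|\sum_is_i|^2+\sum_i(|s_i|^2-n_*)^2$ vanishes exactly on the two circles, has a positive transverse Hessian there, and grows quartically.

Define the depth $t_x=\operatorname{dist}(x,\Lambda\setminus\Gamma)/\xi$. Let $\mathcal I(t)$ be the sum of the terms of $I(\phi)$ supported at depth at least $t$. The mean field of $\omega_2$ equals $\phi/2$ on $S$, so (S3) and (6) give

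$$\mathcal I(1)\le Cu|S|\le CK\Sigma. \tag{S11}$$

### Cost of the wall

At least $q/125$ blocks of $\Gamma$ are bad for $y^0$. By (S7), at least half of them have both means of $d_\pm$ over $Q^*$ above $\theta/2$ for the field $\phi$. For such a block we use the usual Modica–Mortola estimate [14].

Write $[t]=\max\{0,\min\{1,t\}\}$. Put $\varphi=[3d_+/c_0-1]$ and $d=\min\{d_+,d_-\}$. The function $\varphi$ is 0 within $c_0/3$ of $\mathcal V_+$ and 1 within $c_0/3$ of $\mathcal V_-$. Hence

$$d_+\le C(\varphi+d),\qquad d_-\le C(1-\varphi+d),\qquad \varphi(1-\varphi)\le Cd.$$

By (S10), $\varphi$ can vary at $x$ only if $e_x\ge cu$. Thus $|\nabla\varphi|\le C\xi e_x$.

Suppose that $\sum_{Q^*}e_x\le\sqrt u\,b^2$. Then the mean of $d$ is at most $CK^{-1/2}$. For large $K$, the means of $\varphi$ and $1-\varphi$ are at least $c\theta$, and so is the variance of $\varphi$. The Sobolev–Poincaré inequality on a box gives

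$$C\xi\sum_{Q^*}e_x\ge\Big(\sum_{Q^*}|\varphi-\operatorname{mean}\varphi|^{3/2}\Big)^{2/3}\ge c\theta^{2/3}b^2.$$

So in either case $\sum_{Q^*}e_x\ge c\theta^{2/3}\sqrt u\,b^2$. The sets $Q^*$ overlap boundedly and lie at depth at least $K$. Therefore

$$\mathcal I(K-1)\ge c\theta^{2/3}\Sigma. \tag{S12}$$

### Cost of the repair

Sites with $0<t_x\le K$ lie in the outermost blocks of $\Gamma$. These blocks are labelled consistently with $\tau$. Conjugate $\phi$ on those labelled $-$, and outside $\Gamma$ where $\tau=-$. No term of $I$ at depth at most $K$ changes. We keep the name $\phi$ for this field. By (S7),

$$\sum_{0<t_x\le K}d_+(x)\le C\theta b^3q.$$

Each layer of unit depth in this region has at most $C\xi b^2q=C\Sigma/u$ sites.

Set $R=\lceil1/\theta\rceil$ and consider integers $2\le j\le K-R-4$. By (S11), (S12) and telescoping,

$$\sum_j\log\frac{\mathcal I(j-1)}{\mathcal I(j+R+3)}\le C_\theta\log K.$$

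For large $K$, Markov's inequality supplies one $j$ with both

$$\mathcal I(j-1)-\mathcal I(j+R+3)\le C_\theta\frac{\log K}K\,\mathcal I(j+R+3),\qquad u\!\!\sum_{j+R\le t_x\le j+R+3}\!\!d_+(x)\le C\theta\Sigma. \tag{S13}$$

Choose a $C_\theta$-Lipschitz function $\Theta:\mathbb C^3\to[-\pi,\pi]$ that vanishes at distance at least 1 from $\mathcal V_+$ and satisfies $\Theta(e^{i\vartheta}\mathbf s^+)=\vartheta$ for $|\vartheta|\le\pi-\theta$. Let $\psi_x=\sqrt{n_*}e^{i(\alpha+k_0x)}$, with $\alpha$ chosen below. We first unwind the phase and then interpolate to $\psi$:

$$\hat\phi_x=\phi_x\exp\Big\{-i\Big[\frac{t_x-j}R\Big]\Theta(e^{-i\alpha}\mathbf s_x)\Big\},\qquad \phi'_x=\psi_x+[j+R+2-t_x]\,(\hat\phi_x-\psi_x).$$

Terms of $I$ at depth at most $j$ are unchanged. Those at depth at least $j+R+2$ now vanish. We estimate the terms in between.

The unwinding leaves the potential unchanged. Its phase factors at adjacent sites differ by at most $\min\{2,\ C/(R\xi)+C_\theta\sqrt{e_x}\}$. Where they differ at all, $|\phi|\le C+C\sqrt{e_x}$. Each kinetic term of $\hat\phi$ is therefore at most $C_\theta e_x+Cu/R^2$. Summed over the layers, the last contribution is at most $C\Sigma/R\le C\theta\Sigma$.

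The interpolation takes place where the unwinding is complete. Since every kinetic term vanishes on $\psi$, a kinetic term of $\phi'$ is at most twice that of $\hat\phi$, plus $Cu\max|\hat\phi-\psi|^2$ over its sites. A potential term is at most $Cu(|\hat\phi_x-\psi_x|^2+|\hat\phi_x-\psi_x|^4)$. In this region,

$$u\big(|\hat\phi_x-\psi_x|^2+|\hat\phi_x-\psi_x|^4\big)\le C_\theta e_x+Cu\big(d_+(x)+\mathbf 1_x\big). \tag{S14}$$

Here $\mathbf 1_x$ indicates that $d_+(x)\le c_0/2$ and that the nearest point of $\mathcal V_+$ has phase within $\theta$ of $\alpha+\pi$. To check (S14), suppose first that $d_+\le c_0/2$ and $\mathbf 1_x=0$. Then $|\hat\phi_x-\psi_x|\le C_\theta\eta_x$, and (S10) applies. Otherwise $d_++\mathbf 1_x\ge c_0/2$, and the bound $|\hat\phi_x-\psi_x|\le C+\eta_x$ suffices.

The average of $\mathbf 1_x$ over $\alpha$ is at most $\theta/\pi$. For some $\alpha$, its total contribution is thus at most $C\theta\Sigma$. Collecting the terms,

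$$I(\phi)-I(\phi')\ge\mathcal I(j+R+3)-C_\theta\big(\mathcal I(j-1)-\mathcal I(j+R+3)\big)-C\theta\Sigma.$$

By (S12) and (S13), this is at least $(c\theta^{2/3}-C\theta)\Sigma$ for large $K$. Small $\theta$ gives (S9). Inserting it into (S8), with $K$ large, proves (9).

## Chiral long-range order

We next show that, for any two blocks at any distance,

$$\mathbb P(Q\text{ and }Q'\text{ carry the same label})\ge1-e^{-\xi}. \tag{S15}$$

The geometry is handled by a standard parity argument [15]. Let the torus have $m$ blocks along each axis. Call a contour *small* if a smallest enclosing cube has at most $m/2$ blocks per side, and *large* otherwise.

For a contour $\Gamma$, mark each adjacent pair consisting of a block in $\Gamma$ and a block outside $\Gamma$ labelled $-$. Three mutually adjacent blocks contain an even number of marked pairs. If $\Gamma$ is small, every closed path can be deformed through such triangles until it avoids $\Gamma$. Every closed path therefore crosses an even number of marked pairs.

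It follows that there is a function $\tau_\Gamma=\pm1$ that changes sign exactly across these pairs and equals 1 outside the enclosing cube. It is constant on $\Gamma$. Dividing by this constant shows that $\Gamma$ is admissible.

Let $\tau_0$ equal 1 on all contours and the label elsewhere. The product $\tau_0\prod_{\Gamma\text{ small}}\tau_\Gamma$ changes sign exactly across the marked pairs of large contours. It equals 1 on those contours, because each of them leaves every small enclosing cube. The union of all large contours, if non-empty, is thus admissible.

Suppose there is no large contour and no enclosing cube contains $Q$ or $Q'$. Then the product is constant, and $Q,Q'$ carry the same label.

At most $C^q$ connected sets of $q$ blocks have an enclosing cube containing $Q$ or $Q'$. There are also at most $C^q$ unions of large contours with $q$ blocks in total, since each contour has at least $m/2$ blocks and this absorbs the $m^3$ choices of its position. By (9), the exceptional probability is at most $\sum_{q\ge1}C^q\exp(-c\theta^{2/3}K^2\xi q)$. This proves (S15).

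## Magnetisation

Write $M(z)=\langle z,\chi z\rangle$. Since $\chi$ is odd, $\mathbb E_\omega M(z)=\operatorname{Tr}\omega M$.

Let $\omega$ be any state with $D(\omega\|\rho)\le uV$. From $\mathcal F(\rho)\le\mathcal F(\sigma)=0$ and $W\ge\frac14|z|^4-C$ we get

$$D(\omega\|\sigma)+\frac u4\sum_x\mathbb E_\omega|z_x|^4\le CuV.$$

Equations (8) and (10) then give $\mathbb E\|z-\Pi z-G\|^2=o(1)V$. The variable $M(G)$ has mean zero and variance at most $CV/u^2$. The cross term $\langle\Pi z,\chi G\rangle=\langle\Pi z,\Pi\chi G\rangle$ is negligible by (8). Hence

$$\operatorname{Tr}\omega N=\mathbb E_\omega\|\Pi z\|^2+(n_c+o(1))V,\qquad \mathbb E_\omega|M(z)-M(\Pi z)|=o(1)V. \tag{S16}$$

**Density and distribution.** Take $\omega=\rho$. Let $\tau$ now be the label of one fixed block, or $+$ if it is bad. By (S15), the expected spatial mean of $d_\tau$ for $\Pi y$ is at most $C\theta+o(1)$.

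Both $M(\Pi y)$ and $\|\Pi y\|^2$ are sums over $x$ of quadratic forms in $\mathbf s_x$. On $\mathcal V_\pm$ these forms equal $\pm n_*$ and $n_*$. Elsewhere they differ from those values by at most $Cd_\pm(1+|\mathbf s_x|^2)$. The fourth-moment bound gives

$$\mathbb E\big||M(\Pi y)|/V-n_*\big|+\mathbb E\big|\|\Pi y\|^2/V-n_*\big|\le C\sqrt\theta+o(1). \tag{S17}$$

The left side does not depend on $\theta$ or $K$, so it is $o(1)$.

By (S16), the density is $\nu-n_c+o(1)$. Convexity of $p$ then forces $\nu\to n+n_c$ when the density is fixed at $n>n_c$. Thus $n_*=n_0+o(1)$. Both one-sided derivatives of $p$ in $\mu$ also tend to $n$.

The intensities $|z_k|^2$ can be sampled by first measuring the occupations $n_k$ and then drawing independent Gamma variables of mean and variance $n_k+1$. This couples $M(z)$ to a measurement of $M$, with mean square difference at most $\langle N\rangle+V$. Equations (S16) and (S17) now prove the second limit in (4).

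The same limit holds for the mask $\operatorname{sgn}\chi$. The difference $\operatorname{sgn}\chi-\chi$ is odd and its square is at most $C\varepsilon$, so it contributes $o(1)V$ by (10).

**Response to a bias.** The event $\mathcal A=\{M(\Pi y)\ge0\}$ has probability at least $1/2$ by time reversal. Equation (S4) with $S=\Lambda$, together with the fourth-moment bound, gives $\mathbb E|M(\Pi y)-M(\Pi z)|=o(1)V$. Therefore

$$\operatorname{Tr}\omega_{\mathcal A}M=(n_0+o(1))V,\qquad D(\omega_{\mathcal A}\|\rho)\le\log2.$$

With this trial state, $p(\mu,h)-p(\mu,0)\ge h(n_0-o(1))$ for every $h>0$, where the error does not depend on $h$. Thus $m_s\ge n_0-o(1)$.

Conversely, the biased Gibbs state $\rho_h$ satisfies $D(\rho_h\|\rho)\le\beta h\operatorname{Tr}\rho_hN\le uV$ for small $h>0$ at fixed $u$. By (S16) and $|\chi|\le1$,

$$\operatorname{Tr}\rho_hM\le\operatorname{Tr}\rho_hN-(n_c-o(1))V.$$

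Let $L\to\infty$ and then $h\downarrow0$. Convexity gives $m_s\le\partial_\mu^+p(\mu,0)-n_c+o(1)=n_0+o(1)$. This completes part (i).

## The paramagnetic phase

Choose $\kappa>0$ so that the ideal gas at temperature $T_1$ and fugacity $e^{-2\kappa}$ has density greater than $n$. At this fugacity its density increases with $T$. For $\beta\mu\le-\kappa$, the variational principle shows that the interaction changes $\beta p$ by at most $Cu$. Comparing secant slopes between $\beta\mu=-2\kappa$ and $-\kappa$ shows that density $n$ requires $\beta\mu\le-\kappa$. This holds for small $U$, uniformly in $T\ge T_1$.

We apply the loop vertex expansion [16] to the auxiliary-field representation of the Bose gas [17]. With $r$ Trotter steps,

$$Z_r=\mathbb E\,e^{\mathcal L(\eta)},\qquad \mathcal L(\eta)=-\operatorname{Tr}\log(1-\mathcal Te^{i\eta}).$$

Here $\eta$ consists of independent centred real Gaussians of variance $u/r$ on the space-time sites. The matrix $\mathcal T$ advances time cyclically by one step and acts in space as $e^{-B_h/r}$, where $B_h=\beta(\varepsilon-\mu-h\chi)-u/2$. For small $u$ and complex $|\beta h|\le\kappa/4$, we have $\operatorname{Re}B_h\ge\kappa/2$. In particular $|\mathcal L|\le CV$.

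Let $\mathcal G=(1-\mathcal Te^{i\eta})^{-1}$. Conjugation by $e^{c\operatorname{dist}(\cdot,x')}$ commutes with $e^{i\eta}$ and, for small $c$, changes $B_h$ by at most $\kappa/4$. Summing over windings in time gives

$$|\mathcal G(x,t;x',t')|\le Ce^{-c\operatorname{dist}(x,x')}, \tag{S18}$$

uniformly in $\eta,r,L$ and $T\ge T_1$. Derivatives with respect to $\eta$ at a space-time site $X$ obey

$$\partial_X\mathcal L=i(\mathcal G-1)_{XX},\qquad \partial_X\mathcal G=i(\mathcal G-1)|X\rangle\langle X|\mathcal G .$$

A derivative of $\mathcal L$ of order $d$ is thus a sum of $(d-1)!$ cyclic products of $d$ factors obeying (S18).

The tree formula [18] expresses the joint cumulant of smooth functions $F_1,\dots,F_k$ of $\eta$, bounded with all their derivatives, as

$$\sum_{\text{trees on }\{1,\dots,k\}}\mathbb E_{\rm tree}\prod_{ij\in\text{tree}}\Big(\frac ur\nabla_{\eta_i}\!\cdot\nabla_{\eta_j}\Big)\prod_iF_i(\eta_i).$$

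Each $\mathbb E_{\rm tree}$ is a probability average over real replicas $\eta_i$.

Take all $F_i=\mathcal L$. The time sum on each edge cancels its factor $1/r$. Summing positions from the leaves bounds a tree with degrees $d_i$ by $VC^ku^{k-1}\prod_i(d_i-1)!$. There are $(k-2)!/\prod_i(d_i-1)!$ trees with these degrees, and at most $4^k$ degree sequences. The $k$-th cumulant is therefore at most $k!\,CV(Cu)^{k-1}$ in modulus.

For small $u$ the cumulant series converges. Hence $\log Z_r$ is analytic in $|\beta h|<\kappa/4$ and bounded by $CV$. These properties pass to the limits $r\to\infty$ and $L\to\infty$. The pressure is analytic and even in $h$, so $m_s=0$.

Cauchy's estimate also bounds the Duhamel correlation $(M,M)$ by $CV$. The standard inequality [19]

$$\langle M^2\rangle\le(M,M)+\tfrac\beta{12}\langle[M,[H,M]]\rangle$$

gives $\langle M^2\rangle=O(V)$, because the double commutator is bounded by $CU\sum_x(1+\hat n_x^2)$, whose mean is extensive.

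Finally, at finite $r$, $\langle a_x^\dagger a_{x'}\rangle=\mathbb E[\mathcal Oe^{\mathcal L}]/\mathbb E e^{\mathcal L}$, where $\mathcal O$ is an equal-time entry of $\mathcal G-1$. Apply the tree formula with $F_1=\mathcal O$. Its derivatives of order $d$ are sums of $d!$ open chains, and the extra factor $d\le2^d$ only changes the constants. Rooting the position sums at $x$ removes the factor $V$. Thus $\sum_{x'}|\langle a_x^\dagger a_{x'}\rangle|\le C$, which completes part (ii).
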